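\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\mm}{\mathfrak m}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\LR}[1]{\langle #1\rangle}

\title[Critical norm inflation on spheres]{Norm inflation at the critical regularity for the cubic Schr\"odinger equation on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

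\begin{document}

\begin{abstract}
We prove that the cubic Schr\"odinger equation on the sphere $\Sp^d$, focusing or defocusing, exhibits norm inflation at every point of the scaling-critical space $H^{d/2-1}$ when $d=3$ or $d\ge5$. On $\R^d$ and on the torus it is locally well-posed in that space. The result follows from a transfer theorem, valid for all $d\ge3$: at the critical amplitude, any two spectral distributions with the same mass and energy are approximately joined by smooth solutions in arbitrarily short time. The proof uses congruence conditions on the frequencies to embed a controllable system in the resonant dynamics.
\end{abstract}

\maketitle

\section{Introduction}

We study the cubic Schr\"odinger equation on the round sphere of dimension $d\ge3$:
\begin{equation}\label{NLS}
\left\{\begin{aligned}
i\partial_tu+\Delta u&=\kappa|u|^2u,\qquad (t,x)\in[0,T]\times\Sp^d,\\
u(0,x)&=\phi(x),
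\end{aligned}\right.
\end{equation}
where $\kappa=\pm1$. \emph{Norm inflation} occurs at $\phi_0\in H^\sigma$ if for every $\delta>0$ there is a smooth solution on some interval $[0,T]$ with
\[
\|\phi-\phi_0\|_{H^\sigma}<\delta,\qquad T<\delta,\qquad \|u(T)\|_{H^\sigma}>\delta^{-1}.
\]

Throughout the article $s$ denotes the critical index of the Euclidean scaling,
\[
s:=\tfrac d2-1 .
\]
Burq, G\'erard and Tzvetkov proved that \eqref{NLS} is locally well-posed in $H^\sigma$ for $\sigma>s$; see \cite{BGT05,G06}. For $0<\sigma<s$ one has the instability by concentration found by Christ, Colliander and Tao \cite{CCT}, which was carried to manifolds in \cite{BGT05}. We treat the endpoint.

\begin{thm}\label{thm:NI}
Let $d=3$ or $d\ge5$, and let $\kappa=\pm1$.
\begin{enumerate}
\item Norm inflation occurs at every $\phi_0\in H^s(\Sp^d)$.
\item Let $u_N$ be the smooth solution whose initial value is the projection of $\phi_0$ onto the harmonics of degree at most $N$. For all $\phi_0$ in a dense $G_\delta$ subset of $H^s(\Sp^d)$, there are $N_j\to\infty$ and $T_j\to0$ with $\|u_{N_j}(T_j)\|_{H^s}\to\infty$.
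\end{enumerate}
\end{thm}

In particular, the defocusing cubic equation is ill-posed in $H^{1/2}(\Sp^3)$, even for small data.

In several closely related problems the critical space is a space of well-posedness. This is so for the cubic equation on $\R^d$ \cite{CW} and on $\mathbb T^d$, $d\ge3$ \cite{HTT,KK}, and for the quintic and higher odd powers on spheres \cite{H,Z}. For the cubic equation on $\Sp^d$, it was shown in \cite{BGT04} that the endpoint $L^4$ Strichartz estimate fails. This obstructs the usual iteration (see \cite{G06,GP}), but does not by itself exclude a continuous flow. The failure is logarithmic and reflects the fact that the squares are not a $\Lambda(4)$ set. Their $\Lambda(4)$ constant has recently been estimated by Lewko \cite{L} and determined by Demeter \cite{D}; we do not use these results. For the mass-critical equations on tori, a similar logarithm prevents smoothness \cite{K14} and uniform continuity \cite{HK} of the flow in $L^2$. There the critical norm is conserved, so it cannot inflate.

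Our starting point is the work of Kishimoto \cite{K19}. Developing the power series method of \cite{BT,IO}, he proved norm inflation for polynomial nonlinearities on flat domains at all negative supercritical indices. He also reached the critical index in two cases where it equals $-d/2$, by means of a logarithmic gain. Inflation at general data was obtained along these lines by Oh \cite{O}, and part (2) of Theorem~\ref{thm:NI} is modelled on the pathological sets of Sun and Tzvetkov \cite{ST}. In \cite{K19} one term of the series dominates the solution in a negative norm. At a positive index we have to follow a transfer of energy far beyond the range in which the first terms describe it.

\begin{rem}
The dimension $d=4$ must be excluded. There $s=1$, and conservation of mass and energy keeps small solutions small. We do not decide whether \eqref{NLS} is well-posed in $H^1(\Sp^4)$.
\end{rem}

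Our second result shows that these two conservation laws are the only constraints on the spectrum. Put $\M:=\frac{d-1}2+\Z_{\ge0}$. For $m\in\M$ let $\HH_m$ be the space of harmonics of degree $m-\frac{d-1}2$, and let $\Pi_m$ be the projection onto it. Then $-\Delta=m^2-\frac{(d-1)^2}4$ on $\HH_m$. Define the \emph{spectral measure} of $f$ at scale $N$ by
\[
\mm_N[f]:=N^{2s}\sum_{m\in\M}\|\Pi_mf\|_{L^2}^2\,\delta_{m^2/N^2}.
\]
We normalize the Sobolev norms so that
\begin{equation}\label{eq:moment}
\|f\|_{H^\sigma}^2=\sum_m m^{2\sigma}\|\Pi_mf\|_{L^2}^2=N^{2(\sigma-s)}\int\omega^\sigma\,d\mm_N[f](\omega).
\end{equation}
For measures on $(0,\infty)$, we write $\mu_j\to\mu$ if $\int\psi\,\omega^sd\mu_j\to\int\psi\,\omega^sd\mu$ for all bounded continuous $\psi$. This convergence is metrizable.

\begin{thm}\label{thm:transfer}
Let $d\ge3$ and $\kappa=\pm1$, and let $U$ be a smooth solution of the equation near $t=0$. Let $\mu_0,\mu_1$ be finite positive measures with compact support in an open interval $\OO\Subset(0,\infty)$, and assume
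\begin{equation}\label{eq:cons}
\int d\mu_0=\int d\mu_1,\qquad \int\omega\,d\mu_0=\int\omega\,d\mu_1 .
\end{equation}
Then there are $N_j\to\infty$, $T_j\to0$ and finite sums $\phi_j$ of zonal harmonics, with $\mm_{N_j}[\phi_j]$ supported in $\OO$, such that the smooth solution $u_j$ with data $U(0)+\phi_j$ exists on $[0,T_j]$ and
\[
\mm_{N_j}[\phi_j]\to\mu_0,\qquad \mm_{N_j}[u_j(T_j)-U(T_j)]\to\mu_1 .
\]
\end{thm}

This also gives information in the energy-critical dimension: small energy does not control the persistence of regularity, even for a short time.

\begin{cor}\label{cor:four}
Let $d\ge3$, $\sigma>0$ and $\sigma\ne1$. For every $\delta>0$ there is a smooth solution of \eqref{NLS} with
\[
\|\phi\|_{H^s}<\delta,\qquad T<\delta,\qquad \|u(T)\|_{H^\sigma}>\delta^{-1}\|\phi\|_{H^\sigma}.
\]
\end{cor}

Section~\ref{sec:strategy} describes the method and introduces two classes of model systems. They are analysed in Sections~\ref{sec:finite} and \ref{sec:cont}. We prove Theorem~\ref{thm:transfer} in Section~\ref{sec:transfer} and deduce the other results in Section~\ref{sec:NI}. The appendices contain the facts on spherical harmonics and on resonances used along the way.

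\section{Strategy for proof}\label{sec:strategy}

After multiplying $u$ by $e^{-it(d-1)^2/4}$, write $u=\sum_m m^{-s}e^{-itm^2}v_m(t)$ with $v_m\in\HH_m$. The equation becomes
\begin{equation}\label{eq:v}
i\dot v_m=\kappa\sum_{m_1,m_2,m_3}e^{-it\Phi}\,\mathbf K_m(v_{m_1},v_{m_2},v_{m_3}),
\end{equation}
where
\[
\Phi:=m_1^2+m_2^2-m_3^2-m^2,\qquad
\mathbf K_m(f_1,f_2,f_3):=\Big(\frac m{m_1m_2m_3}\Big)^s\Pi_m(f_1f_2\bar f_3).
\]
Let $e_m\in\HH_m$ be the $L^2$-normalized real zonal harmonic that is positive at the north pole. The set $\M_0:=\frac{d-1}2+2\Z_{\ge0}$ corresponds to the even degrees. The following lemma is proved in Appendix~\ref{app:harm}.

\begin{lem}\label{lem:harm}
\begin{enumerate}
\item If $f\in\HH_m$ and $f'\in\HH_{m'}$, then
$\|ff'\|_{L^2}\lesssim\min(m,m')^s\|f\|_{L^2}\|f'\|_{L^2}$.
\item There is a continuous symmetric function $\Gamma$ on $(0,\infty)^4$, homogeneous of degree $2s$, such that
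\[
M^{-2s}\int_{\Sp^d}e_{m_1}e_{m_2}e_{m_3}e_{m_4}\to\Gamma(k_1,k_2,k_3,k_4)
\]
whenever $M\to\infty$, $m_i\in\M_0$ and $m_i/M\to k_i$. It satisfies $|\Gamma|\lesssim(k_ik_j)^s$ for $i\ne j$.
\item $\Gamma>0$ if $k_1^2+k_2^2=k_3^2+k_4^2$. For distinct $k_1,\dots,k_J$, the matrix $(\Gamma(k_i,k_j,k_i,k_j))_{i,j}$ is invertible.
\end{enumerate}
\end{lem}

Since $\mathbf K_m=0$ for $m>m_1+m_2+m_3$, part (1) and duality give
\begin{equation}\label{eq:Kbound}
\|\mathbf K_m(f_1,f_2,f_3)\|_{L^2}\lesssim\min\Big(1,\frac m{\max m_i}\Big)^s\prod_i\|f_i\|_{L^2}.
\end{equation}
We use two normalizations of the limiting coefficient:
\[
K:=\Big(\frac{k_4}{k_1k_2k_3}\Big)^s\Gamma,\qquad W:=\frac{\Gamma}{4\sqrt{k_1k_2k_3k_4}} .
\]
On the resonant set $k_1^2+k_2^2=k_3^2+k_4^2$ we have
\begin{equation}\label{eq:Kres}
|K|\lesssim k_4/k_{\max}\lesssim1,\qquad k_{\max}:=\max(k_1,k_2,k_3).
\end{equation}
Indeed, if two of $k_1,k_2,k_3$ are below $k_{\max}/2$, then $k_4\sim k_{\max}$ and $|K|\lesssim1$. Otherwise we bound $\Gamma$ using $k_4$ and $\min(k_1,k_2,k_3)$. This gives $|K|\lesssim(k_4/k_{\max})^{2s}$, and $2s\ge1$.

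We place the data at frequencies $m=Mn$, with $n\sim L$ and $M\gg L\gg1$. As $M\to\infty$, only the interactions with $n_1^2+n_2^2-n_3^2=n^2$ survive. Each $n$ takes part in about $L\log L$ of them, while data of unit critical norm have coefficients of size $L^{-1/2}$. The solution therefore evolves on the time scale $1/\log L$. As $L\to\infty$, its evolution is governed by the operator
\[
\TT(g_1,g_2,g_3)(k):=\int K(k_1,k_2,k_3,k)\,g_1(k_1)g_2(k_2)\overline{g_3(k_3)}\,d\nu_k .
\]
Here $\nu_k$ is the measure $d\vartheta\,dk_3$ on the surface
\[
(k_1,k_2)=(k^2+k_3^2)^{1/2}(\cos\vartheta,\sin\vartheta),\qquad 0<\vartheta<\tfrac\pi2,\quad k_3>0 .
\]
This is a radial analogue of the continuous resonant equation of Faou, Germain and Hani \cite{FGH}. Any transfer that it achieves in a finite time takes place in a vanishing time for \eqref{NLS}.

We do not study this single equation. By prescribing the residue of $n^2$ modulo a suitable integer, we can split the solution into components and choose both the pattern and the strength of their interactions. This leads to the following systems.

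\begin{defn}
Let $\Lambda$ be a finite subset of some $\Z^D$, and let $\beta_\la>0$ for $\la\in\Lambda$. We write $\sum^\beta_{(\la)}$ for the sum over $(\la_1,\la_2,\la_3)\in\Lambda^3$ with $\la_1+\la_2-\la_3=\la$, each term being multiplied by $(\beta_{\la_1}\beta_{\la_2}\beta_{\la_3}\beta_\la)^{1/2}$.

A \emph{continuous system} is a system
\begin{equation}\label{eq:C}
i\partial_\tau g_\la=\sum\nolimits^\beta_{(\la)}\TT(g_{\la_1},g_{\la_2},g_{\la_3}),\qquad\la\in\Lambda .
\end{equation}
Its solutions are taken in $C^1([0,S];\mathcal X^\Lambda)$, where $\mathcal X$ is the space of continuous functions on $(0,\infty)$ with $\sup k^{-1}\LR k^4|g(k)|<\infty$. The spectral measure of $g$ is the image of $\sum_\la k^{-2s}|g_\la|^2dk$ under $k\mapsto k^2$.

A \emph{finite system} is a system
\begin{equation}\label{eq:F}
i\dot b_\la=\sum\nolimits^\beta_{(\la)}W(k_{\la_1},k_{\la_2},k_{\la_3},k_\la)\,b_{\la_1}b_{\la_2}\bar b_{\la_3},\qquad\la\in\Lambda ,
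\end{equation}
where $k_\la>0$, $k_\la^2\in\OO$, and $k_\la^2$ is an affine function of $\la$. The spectral measure of $b$ is $\sum|b_\la|^2\delta_{k_\la^2}$.

A class of systems \emph{joins} $\mu_0$ to $\mu_1$ if there is a sequence of solutions, each of some system in the class on some interval $[0,S]$, whose initial spectral measures are supported in $\OO$ and tend to $\mu_0$, and whose final spectral measures tend to $\mu_1$.
\end{defn}

Both kinds of system are invariant under $g\mapsto Ag(A^2\tau)$, so spectral measures may be multiplied by any positive constant. Finite systems conserve $\sum|b_\la|^2$ and have global solutions. From now on $\mu_0,\mu_1$ are as in Theorem~\ref{thm:transfer}.

\begin{prop}\label{prop:F}
Finite systems join $\mu_0$ to $\mu_1$.
\end{prop}

\begin{prop}\label{prop:C}
Continuous systems join $\mu_0$ to $\mu_1$.
\end{prop}

The reduction of an energy cascade to a finite resonant system is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, whose solutions shadow a heteroclinic chain over a long time. We instead steer the system by time-dependent potentials, which are generated by auxiliary modes of negligible mass. Auxiliary modes also serve as clocks in Tao's averaged Navier--Stokes construction \cite{T}.

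All but one of our approximation steps rely on the following consequence of Gronwall's inequality.

\begin{lem}\label{lem:stab}
Let $X$ be a Banach space. Let $\mathcal N:[0,S]\times X\to X$ be continuous, and Lipschitz in the second variable with constant $C_0$ on the ball of radius $R+1$. Suppose that $z\in C^1([0,S];X)$ satisfies $\|z\|\le R$ and $\|i\dot z-\mathcal N(\tau,z)\|\le\e$, where $\e Se^{C_0S}<1$. Then the solution of $i\dot w=\mathcal N(\tau,w)$, $w(0)=z(0)$, exists on $[0,S]$, and $\|w-z\|\le\e Se^{C_0S}$.
\end{lem}

\section{Proof of Proposition~\ref{prop:F}}\label{sec:finite}

Take a fine arithmetic progression $k_1^2<\dots<k_J^2$ in $\OO$ whose convex hull contains both supports. Move each element of mass to the two neighbouring grid points, preserving its mean, and then add the same small mass at every grid point. This preserves \eqref{eq:cons}. We may therefore assume that $\mu_i=\sum_jI^i_j\delta_{k_j^2}$ for $i=0,1$, where
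\begin{equation}\label{eq:I}
I^i_j>0,\qquad\sum_j(I^1_j-I^0_j)=\sum_jj\,(I^1_j-I^0_j)=0 .
\end{equation}
Put $W_{ij}:=W(k_i,k_j,k_i,k_j)>0$ and $\alpha_j:=1/W_{j1}$. Let $N_j(b)$ be the right side of \eqref{eq:F} for $\Lambda=\{1,\dots,J\}$ and $\beta=\alpha$. We first allow external potentials.

\begin{lem}\label{lem:control}
There are $S>0$, smooth real functions $V_j$ on $[0,S]$ and a solution of
\begin{equation}\label{eq:control}
i\dot b_j=V_j(\tau)b_j+N_j(b),\qquad 1\le j\le J,
\end{equation}
with $|b_j(0)|^2=I_j^0$ and with $|b_j(S)|^2$ as close to $I_j^1$ as we wish.
\end{lem}

\begin{proof}
This is the relaxation argument of control theory; see \cite{AS}. Write $b_j=\sqrt{I_j}e^{i\varphi_j}$. Let $\mathcal V$ contain one vector from each pair $\pm v$ of nonzero vectors $v=\mathbf e_{j_1}+\mathbf e_{j_2}-\mathbf e_{j_3}-\mathbf e_{j_4}\in\Z^J$ with $j_1+j_2=j_3+j_4$. The Hamiltonian is
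\[
H=\tfrac12\sum_j\bar b_jN_j(b)=H_0(I)+\sum_{v\in\mathcal V}A_v(I)\cos(v\cdot\varphi),
\]
and $A_v>0$ on $(0,\infty)^J$ by Lemma~\ref{lem:harm}(3). A smooth curve $b$ with nonvanishing components solves \eqref{eq:control} for some real $V_j$ exactly when each $(i\dot b_j-N_j)/b_j$ is real. This condition reads
\begin{equation}\label{eq:action}
\dot I=F(I,\varphi):=\nabla_\varphi H=-\sum_{v\in\mathcal V}A_v(I)\sin(v\cdot\varphi)\,v .
\end{equation}
Hence the smooth function $\varphi(\tau)$ is at our disposal.

Up to sign, $\mathcal V$ contains the vectors $\mathbf e_{j-1}-2\mathbf e_j+\mathbf e_{j+1}$. By \eqref{eq:I} we can thus write $I^1-I^0=\sum r_vv$. Let $\bar I(\tau):=I^0+\frac\tau S(I^1-I^0)$. For large $S$,
\[
p_\tau(\varphi):=1-\frac2S\sum_{v\in\mathcal V}\frac{r_v}{A_v(\bar I(\tau))}\sin(v\cdot\varphi)
\]
is a probability density for the normalized Haar measure on the torus. Orthogonality of the sines gives $\int F(\bar I(\tau),\varphi)p_\tau(\varphi)\,d\varphi=\bar I'(\tau)$.

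Divide $[0,S]$ into short intervals. On each of them choose a step function $\varphi(\tau)$ whose distribution approximates $p_\tau$ at the left endpoint, and then smooth the jumps. In this way
\[
\sup_{\tau\le S}\Big|\int_0^\tau\big(F(\bar I,\varphi)-\bar I'\big)\,d\tau'\Big|
\]
becomes arbitrarily small. By Gronwall's inequality, the solution of \eqref{eq:action} with $I(0)=I^0$ stays arbitrarily close to $\bar I$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:F}]
Fix a solution $b^\circ$ from Lemma~\ref{lem:control}.

\underline{Step 1}: The potentials are produced by travelling waves.

The matrix $D_{ij}:=\alpha_i\alpha_jW_{ij}$ is invertible by Lemma~\ref{lem:harm}(3). Hence there are smooth $2\pi$-periodic functions $f_j$ and real constants $\Omega_i$ with
\[
\Omega_i+\sum_jD_{ij}f_j(-\tau/S)=V_i(\tau),\qquad0\le\tau\le S .
\]
Adding a constant to the $f_j$ and adjusting the $\Omega_i$, we make all $f_j$ positive. For $\gamma>0$ consider the following system for functions of $(\tau,\theta)\in[0,S]\times\R/2\pi\Z$:
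\begin{equation}\label{eq:clock}
\begin{aligned}
i\partial_\tau b_j&=\Omega_jb_j+N_j(b)+2\gamma\sum_{j'}D_{jj'}|c_{j'}|^2b_j,\\
i(\partial_\tau+S^{-1}\partial_\theta)c_j&=\sum_{j'}D_{jj'}\big(2\gamma|b_{j'}|^2+(2-\delta_{jj'})\gamma^2|c_{j'}|^2\big)c_j .
\end{aligned}
\end{equation}
Take $c_j(0)=(f_j/2\gamma)^{1/2}$ and $b(0,\theta)=\chi(\theta)b^\circ(0)$. Here $\chi$ is smooth, $0\le\chi\le1$, $\chi=1$ for $|\theta|\le\e-\e^2$, and $\chi=0$ for $\e\le|\theta|\le\pi$.

The second equation forces $2\gamma|c_j|^2=f_j(\theta-\tau/S)$, whatever $b$ is. The first is then an ordinary differential equation with parameter $\theta$. It does not involve $\gamma$, it conserves $\sum|b_j|^2$, and at $\theta=0$ it is \eqref{eq:control}. Solving it and then integrating the second equation, we obtain a smooth solution of \eqref{eq:clock}. Take $\gamma=\e^{-2}$. As $\e\to0$, continuity in $\theta$ gives
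\begin{equation}\label{eq:clocklimit}
\frac1{2\e}\int|b_j(\tau,\theta)|^2d\theta\to|b_j^\circ(\tau)|^2,\qquad
\frac1{2\e}\int|c_j(\tau,\theta)|^2d\theta\to0 .
\end{equation}

\underline{Step 2}: Truncation.

Fix $\e$, and consider the Galerkin truncation of \eqref{eq:clock} to the modes $e^{il\theta}$ with $|l|\le R$. As $R\to\infty$, its solution converges to that of \eqref{eq:clock} in the Wiener algebra, uniformly on $[0,S]$. Indeed, the linear flow is isometric there. After conjugating by it, Lemma~\ref{lem:stab} applies to the Fourier truncation of the smooth solution.

\underline{Step 3}: The linear terms are produced by one more mode.

Fix $R$, and let $\mathbf e_0,\dots,\mathbf e_J$ now be the standard basis of $\Z^{J+1}$. Let $\Lambda\subset\Z^{J+1}\times\Z\times\Z$ consist of
\[
(0,j,l),\quad(\mathbf e_j,j,l)\qquad(1\le j\le J,\ |l|\le R),\qquad\text{and}\qquad *:=(\mathbf e_0,1,0).
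\]
Set $k_\la:=k_j$, where $j$ is the middle coordinate of $\la$. The first two families represent the Fourier coefficients of $b_j$ and of $c_j$. For large $P$ put
\[
\beta_{(0,j,l)}:=\alpha_j\Big(1+\frac{\Omega_j}P\Big),\qquad
\beta_{(\mathbf e_j,j,l)}:=\alpha_j\Big(\gamma+\frac l{SP}\Big),\qquad
\beta_*:=\frac{P^2}2,
\]
and take $b_*(0)=P^{-1/2}$.

If $\la_1+\la_2=\la_3+\la_4$, the first coordinates of $\la_1,\la_2$ agree with those of $\la_3,\la_4$ in some order. Unless they all vanish, the middle coordinates agree in the same order. If $*$ occurs, then $\{\la_1,\la_2\}=\{\la_3,\la_4\}$. Consequently $|b_*|^2=1/P$ for all time, and the only effect of $*$ on another mode is the term
\[
2\beta_*|b_*|^2\beta_\la W_{j1}b_\la=
\begin{cases}(P+\Omega_j)b_\la,&\la=(0,j,l),\\ (\gamma P+l/S)b_\la,&\la=(\mathbf e_j,j,l).\end{cases}
\]
Each of the two families has its own phase invariance, so the constants $P$ and $\gamma P$ can be removed without changing any modulus. After this, the coefficients of the system converge as $P\to\infty$ to those of the Galerkin system in Step 2. The solutions converge as well.

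We now choose $\e$, $R$ and $P$ in this order, and multiply the spectral measures by $\pi/\e$. The claim follows from \eqref{eq:clocklimit} and Lemma~\ref{lem:control}.
\end{proof}

\section{Proof of Proposition~\ref{prop:C}}\label{sec:cont}

Fix a solution $b$ of a finite system on $[0,S]$. We approximate its spectral measures using the continuous system with the same $\Lambda$ and $\beta$, replacing each mode by a narrow band of frequencies.

Write $g_i(k)=kG_i(k^2)$, $\omega_i=k_i^2$ and $\omega=k^2$. Since $d\nu_k=d\omega_1d\omega_2/(4k_1k_2k_3)$,
\begin{equation}\label{eq:Tomega}
\frac{\TT(g_1,g_2,g_3)(k)}k=\iint\frac K{4k}\,G_1(\omega_1)G_2(\omega_2)\overline{G_3(\omega_3)}\,d\omega_1d\omega_2,
\end{equation}
where $\omega_3=\omega_1+\omega_2-\omega$ and all $\omega_i$ are positive. For $0<\delta\le1$ define
\[
\|g\|_{\la,\delta}:=\sup_{k>0}\ \delta\,\Big\langle\frac{k^2-k_\la^2}\delta\Big\rangle^2\,\frac{|g(k)|}k .
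\]
Each of these norms is equivalent to that of $\mathcal X$.

\begin{lem}\label{lem:T}
If $\la_1+\la_2-\la_3=\la$, then
$\|\TT(g_1,g_2,g_3)\|_{\la,\delta}\lesssim\prod_i\|g_i\|_{\la_i,\delta}$, uniformly in $\delta$. In particular, $\TT$ is bounded on $\mathcal X$.
\end{lem}

\begin{proof}
Put $y_i=(\omega_i-k_{\la_i}^2)/\delta$ and $y=(\omega-k_\la^2)/\delta$. Then $y=y_1+y_2-y_3$, so one of the $|y_i|$ is at least $|y|/3$. The corresponding factor supplies $\delta^{-1}\LR y^{-2}$. Integrate in the other two variables. By \eqref{eq:Kres}, $|K|/k\lesssim\omega_i^{-1/2}$ for each $i$, and
\[
\int_0^\infty(1+\omega_i^{-1/2})\,\delta^{-1}\LR{y_i}^{-2}d\omega_i\lesssim1 .
\]
This proves the estimate. Continuity in $k$ follows by dominated convergence in the variables $(\vartheta,k_3)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:C}]
Let $\chi$ be a function on $\R$ whose Fourier transform is smooth and compactly supported. For $x\in\R$ let $B(\cdot,x)$ solve \eqref{eq:F} with data $\chi(x)b(0)$. The flow is smooth and fixes the origin, so $B$ is a $C^1$ function of $\tau$ with values in the Schwartz space. Write $B_\la(\tau,x)=\int e^{ixy}\hat B_\la(\tau,y)\,dy$, and set
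\[
g^\delta_\la(\tau,k):=\delta^{-1}k_\la^{s-1/2}\,k\,\hat B_\la\Big(\tau,\frac{k^2-k_\la^2}\delta\Big).
\]
The norms $\|g_\la^\delta\|_{\la,\delta}$ are bounded uniformly in $\delta$ and $\tau\le S$. We have the identity
\[
\frac K{4k}(k_1k_2k_3)^{s-1/2}=k^{s-1/2}W .
\]
It shows that $g^\delta$ would solve \eqref{eq:C} exactly if, in \eqref{eq:Tomega}, the kernel $K/4k$ were frozen at $(k_{\la_1},k_{\la_2},k_{\la_3},k_\la)$ and the integral were extended to $\R^2$.

Where all $|y_i|\le\delta^{-1/2}$, the true and frozen kernels differ by $o(1)$ as $\delta\to0$. Elsewhere one factor is restricted to $|y_i|>\delta^{-1/2}$, and this restriction has norm $o(1)$. The proof of Lemma~\ref{lem:T} applies to both kernels. Thus $g^\delta$ solves \eqref{eq:C} up to an error $o(1)$ in the norms $\|\cdot\|_{\la,\delta}$. By Lemma~\ref{lem:stab}, the solution $g$ with data $g^\delta(0)$ exists on $[0,S]$ and $\|g_\la-g_\la^\delta\|_{\la,\delta}\to0$.

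Since $\delta\|g\|_{L^2}^2\lesssim\|g\|_{\la,\delta}^2$, we obtain for bounded continuous $\psi$
\[
4\pi\delta\int\psi(k^2)|g_\la(\tau,k)|^2dk\to\psi(k_\la^2)\,k_\la^{2s}\,\|B_\la(\tau)\|_{L^2(\R)}^2 .
\]
For small $\delta$ the initial spectral measure is supported in $\OO$. Finally, let $\chi\to\mathbf 1_{[0,1]}$ in $L^2$. The flow of \eqref{eq:F} is continuous and preserves the Euclidean norm, so $B(\tau)\to\mathbf 1_{[0,1]}b(\tau)$ in $L^2$. The claim follows from Proposition~\ref{prop:F} and scaling.
\end{proof}

\section{Proof of Theorem~\ref{thm:transfer}}\label{sec:transfer}

Fix a solution $g$ of a continuous system on $[0,S]$ whose initial spectral measure is supported in $\OO$. By Proposition~\ref{prop:C}, it is enough to approximate its initial and final spectral measures in the manner of Theorem~\ref{thm:transfer}. Applying a suitable linear map $\Z^D\to\Z$, which neither creates nor destroys additive quadruples, we may assume $\Lambda\subset\Z$.

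We first encode $\Lambda$ and $\beta$ by congruences. Let $\Lambda':=\Lambda+\Lambda-\Lambda$, and let $\ell$ be its diameter. Choose distinct primes $p_\la\equiv1\pmod{8\cdot\ell!}$ for $\la\in\Lambda'$. By quadratic reciprocity, every nonzero integer of modulus at most $\ell$ is a nonzero square modulo each of them. Put $q:=\prod p_\la^3$, and choose $r\in\Z$ with
\[
r+\la\equiv\begin{cases}p_\la^2,&\la\in\Lambda,\\ p_\la,&\la\in\Lambda'\setminus\Lambda\end{cases}\pmod{p_\la^3}.
\]
Modulo $p^3$, a square unit has two square roots, $p^2$ has $2p$, and $p$ has none. The number $\rho_\la$ of square roots of $r+\la$ modulo $q$ is therefore
\begin{equation}\label{eq:rho}
\rho_\la=2^{\#\Lambda'}p_\la\quad(\la\in\Lambda),\qquad\rho_\la=0\quad(\la\in\Lambda'\setminus\Lambda).
\end{equation}
By the prime number theorem in progressions, $(p_\la)_{\la\in\Lambda}$ can be taken as nearly proportional to $\beta$ as we wish. A small change in $\beta$ changes $g$ little, by Lemmas~\ref{lem:stab} and \ref{lem:T}, and a common factor in $\beta$ only rescales time. Hence we may assume that $\beta_\la=\rho_\la$.

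Let $q_0=2$ for odd $d$ and $q_0=4$ for even $d$. Put $Q:=q_0q$ and
\[
\A:=\{n\ge1:n\equiv1\ (q_0)\},\qquad\A_\la:=\{n\in\A:n^2\equiv r+\la\ (q)\}.
\]
The sets $\A_\la$ are disjoint and have densities $\rho_\la/Q$. If $M\in\M_0$ and $n$ is odd, then $Mn\in\M_0$ exactly when $n\in\A$. Let $\mathcal S(n)$ be the set of triples of positive integers with $n_1^2+n_2^2-n_3^2=n^2$. The next lemma is proved in Appendix~\ref{app:count}.

\begin{lem}\label{lem:count}
\begin{enumerate}
\item For $n\ge1$ and $B\ge2$, at most $CB\log B$ triples in $\mathcal S(n)$ satisfy $\min(n_1,n_2)\le B$ and $n_3\le B$.
\item There is $c_*>0$ with the following property. Let $\la_1+\la_2-\la_3=\la$ in $\Lambda$, and let $F\in C_c((0,\infty)^3)$. If $L\to\infty$, $n\in\A_\la$ and $n/L\to k>0$, then
\[
\frac1{L\log L}\sum_{\mathcal S(n)\cap(\A_{\la_1}\times\A_{\la_2}\times\A_{\la_3})}F\Big(\frac{n_1}L,\frac{n_2}L,\frac{n_3}L\Big)\to c_*\rho_{\la_1}\rho_{\la_2}\rho_{\la_3}\int F\,d\nu_k .
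\]
\end{enumerate}
\end{lem}

For scalar or $L^2$-valued sequences set
\[
\|w\|_{L,\alpha}:=\sup_{n\ge1}L^{1/2}\LR{n/L}^\alpha\|w_n\|,\qquad\|w\|_L:=\|w\|_{L,2}.
\]
Note that $\|w\|_{\ell^2}\lesssim\|w\|_L$. For $M\in\M_0$ we consider sequences with $w_n\in\HH_{Mn}$, where $\HH_{Mn}:=\{0\}$ if $Mn\notin\M$. For such $w$, and for scalar sequences $z$, define
\begin{align*}
\RR^M(w)_n&:=\sum_{\mathcal S(n)}\mathbf K_{Mn}(w_{n_1},w_{n_2},w_{n_3}),\\
\RR(z)_n&:=\mathbf 1_\A(n)\sum_{\mathcal S(n)}K(n_1,n_2,n_3,n)\,z_{n_1}z_{n_2}\bar z_{n_3}.
\end{align*}
As trilinear maps, these satisfy
\begin{equation}\label{eq:Rbound}
\|\RR^M\|+\|\RR\|\lesssim\log L\qquad\text{for the norms }\|\cdot\|_{L,2}\text{ and }\|\cdot\|_{L,3},
\end{equation}
uniformly in $M$ and $L\ge2$. To see this, note that the coefficients are bounded and that $\max(n_1,n_2)\ge n/2$, which supplies the weight. By Lemma~\ref{lem:count}(1), the weights of the other two factors have sum $\lesssim\sum_{j\ge0}2^{-2j}2^jL\log(2^jL)\lesssim L\log L$.

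Our approximate solution is
\[
z_n(\tau):=(L\rho_\la)^{-1/2}g_\la(\tau,n/L)\quad\text{for }n\in\A_\la,\ \la\in\Lambda,
\]
and $z_n:=0$ for all other $n$. It is bounded in $\|\cdot\|_{L,3}$ uniformly in $L$, and $z(0)$ has finite support.

\begin{lem}\label{lem:consistent}
As $L\to\infty$, \ $\sup_{\tau\le S}\|i\partial_\tau z-(c_*\log L)^{-1}\RR(z)\|_L\to0$.
\end{lem}

\begin{proof}
If $\RR(z)_n\ne0$, then $n^2\equiv r+\la\pmod q$ for some $\la\in\Lambda'$, and \eqref{eq:rho} forces $\la\in\Lambda$. So we need only consider $n\in\A_\la$.

Express $\partial_\tau z$ through \eqref{eq:C}. Both terms are then trilinear in $g$ and bounded, uniformly in $L$, for the norm $\sup\LR k^2|g(k)|$. For the second term this is \eqref{eq:Rbound}. For the first it follows from $\int\LR{k_3}^{-2}d\nu_k\lesssim1$. A continuous cutoff of $g$ to $[\eta,1/\eta]$ changes it by $O(\eta)$ in this norm. It therefore suffices to compare the two expressions for functions supported in $[\eta,1/\eta]$. In that case both vanish for $n>2L/\eta$.

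By compactness we may consider sequences along which $\tau$ converges and $n/L\to k$. If $k=0$, both expressions, multiplied by $L^{1/2}$, tend to zero by \eqref{eq:Kres} and Lemma~\ref{lem:count}(1). If $k>0$, recall that $K$ is continuous and homogeneous of degree zero. Lemma~\ref{lem:count}(2) shows that both, multiplied by $L^{1/2}$, tend to
\[
\sum_{\la_1+\la_2-\la_3=\la}(\rho_{\la_1}\rho_{\la_2}\rho_{\la_3})^{1/2}\,\TT(g_{\la_1},g_{\la_2},g_{\la_3})(k).\qedhere
\]
\end{proof}

Next we include the background. Let $v^U$ be the solution of \eqref{eq:v} that corresponds to $U$. On a fixed interval near $0$, the norms $\|v_m^U\|_{C^1_tL^2}$ are summable in $m$. Given $w$, set $\tilde w_{Mn}:=w_n$, and $\tilde w_m:=0$ for all other $m$.

Insert $v^U+\tilde w$ in the right side of \eqref{eq:v}. Give a factor $w_{n_i}$ the \emph{index} $n_i$, and a factor $v^U_{m_i}$ the index $n_i=0$. Put $h:=n_1^2+n_2^2-n_3^2$, and call a term \emph{resonant} if $m^2=M^2h$. In that case $\sqrt h$ is rational, so $m=Mn$ with $n$ a positive integer. Keeping only the resonant terms, we get the system
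\begin{equation}\label{eq:R}
i\dot w=\kappa\RR^M(w)+\kappa\mathcal P^M(t,w),
\end{equation}
where $\mathcal P^M$ collects those with at least one factor $v^U$.

The map $\mathcal P^M$ is the sum of a linear and a quadratic map, both bounded for $\|\cdot\|_L$ uniformly in $L,M,t$. For the linear part this follows from \eqref{eq:Kbound}, since the nonzero index equals $n$. In the quadratic part the nonzero indices satisfy $a^2\pm b^2=n^2$. There are $O(n^{1/8})$ such pairs by the divisor bound. One index is at least $n/2$ and the other is at least $\sqrt n$. The norm is therefore $\lesssim\sup_nL^{-1/2}n^{1/8}\LR{\sqrt n/L}^{-2}\lesssim1$.

From now on $M$ tends to infinity in $\M_0$ along a sequence for which
\begin{equation}\label{eq:M}
\min\{|M^2h-m^2|:m\in\M,\ m^2\ne M^2h\}\to\infty\qquad\text{for every }h\in\Z\setminus\{0\}.
\end{equation}
Such a sequence exists. The condition is automatic if $h$ is negative or a square. For other $h$ the minimum is at least $\frac M2\operatorname{dist}(2M\sqrt h,\Z)$. By equidistribution, the set of $M$ for which this lies below a given bound has density zero. A diagonal choice gives \eqref{eq:M}.

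\begin{lem}\label{lem:average}
Let $U$ be smooth on $[0,T]$. Let $w^M$ solve \eqref{eq:R} on $[0,T]$ with finitely supported data, and assume $\|w_n^M\|_{C^1_tL^2}\le Cn^{-2}$ uniformly in $M$. For large $M$, the solution $v$ of \eqref{eq:v} with data $v^U(0)+\tilde w^M(0)$ exists on $[0,T]$ and defines a smooth solution of \eqref{NLS}. Moreover,
\[
\sup_{t\le T}\sum_m\|v_m-v_m^U-\tilde w^M_m\|_{L^2}\to0 .
\]
\end{lem}

\begin{proof}
For an interval $I=[t_0,t_1]$, let $\mathcal B(I)$ be the space of $L^2$-valued functions of the form $f(t)=\int e^{i\xi t}d\varrho(\xi)$ on $I$. The norm is the infimum of the total variations of the measures $\varrho$. It dominates the supremum norm and is unchanged by modulation, and bounded trilinear maps act boundedly on $\mathcal B(I)$. Extension and Plancherel's theorem give $\|f\|_{\mathcal B(I)}\lesssim\sup\|f\|+|I|\sup\|f'\|$. Consequently
\begin{equation}\label{eq:duh}
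\Big\|\int_{t_0}^te^{i\xi t'}dt'\Big\|_{\mathcal B(I)}\lesssim\min(|I|,|\xi|^{-1}).
\end{equation}
For $\xi\in\R$ and $Y\ge1$, there are $O(\sqrt Y)$ values $m\in\M$ with $|\xi+m^2|\le Y$. Summing dyadically, we get
\begin{equation}\label{eq:msum}
\sum_m\min\big(Y^{-1},|\xi+m^2|^{-1}\big)\lesssim Y^{-1/2}.
\end{equation}
Let $\|v\|_{X(I)}:=\sum_m\|v_m\|_{\mathcal B(I)}$, with $|I|\le1$. By \eqref{eq:Kbound}, \eqref{eq:duh} and \eqref{eq:msum}, the trilinear Duhamel operator of \eqref{eq:v} has norm $\lesssim|I|^{1/2}$ on $X(I)$. Thus \eqref{eq:v} is solved by contraction for a time that depends only on $\sum_m\|v_m(t_0)\|$. Since $m\le3\max m_i$, the same estimate holds with a weight $m^\sigma$ on the output and on one input. Hence the solution is smooth as long as $\sum_m\|v_m\|$ stays bounded.

The functions $v^U+\tilde w^M$ are bounded in $X([0,T])$. We claim that they satisfy the integral equation up to an error $o(1)$ in this space. The error consists of the non-resonant terms with at least one factor $w^M$. A $C^1$ function $f$ on $[0,T]$ has an extension with $\LR\xi\hat f\in L^2$, so \eqref{eq:duh} and the Cauchy--Schwarz inequality give
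\[
\Big\|\int_0^te^{-it'\Phi}f\,dt'\Big\|_{\mathcal B([0,T])}\lesssim_T\LR\Phi^{-1}\|f\|_{C^1}.
\]
A fixed triple of factors therefore contributes at most the product of their $C^1$ norms, times a constant, times
\begin{equation}\label{eq:err}
\sum_{m^2\ne M^2h}\min(1,m/M)^s\LR\Phi^{-1}.
\end{equation}
This sum is uniformly bounded by \eqref{eq:msum}. For the fixed triple, $\Phi$ differs from $M^2h-m^2$ by a constant independent of $M$. If $h\ne0$, then \eqref{eq:err} tends to zero by \eqref{eq:M} and \eqref{eq:msum}. If $h=0$, it tends to zero because of the factor $\min(1,m/M)^s$. The $C^1$ norms have summable majorants independent of $M$, so dominated convergence proves the claim.

Divide $[0,T]$ into finitely many intervals $I=[t_0,t_1]$, short enough for the contraction and independent of $M$. On each of them in turn,
\[
\|v-v^U-\tilde w^M\|_{X(I)}\le2\sum_m\|(v-v^U-\tilde w^M)_m(t_0)\|+o(1),
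\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $\kappa=1$, and put $z^M_n:=z_ne_{Mn}$ for $n\in\A$ and $z_n^M:=0$ otherwise. Products of zonal harmonics of even degree are zonal and antipodally even. Thus $\RR^M(z^M)_n$ vanishes for $n\notin\A$, and is a multiple of $e_{Mn}$ for $n\in\A$. For fixed $L$,
\[
\sup_{\tau\le S}\big\|\big(\RR^M(z^M)_n-\RR(z)_ne_{Mn}\big)_n\big\|_L\to0\qquad(M\to\infty).
\]
For each $n$ this follows from Lemma~\ref{lem:harm}(2) and dominated convergence. Large $n$ are controlled by \eqref{eq:Rbound} for $\|\cdot\|_{L,3}$.

Write \eqref{eq:R} in the time $\tau=c_*t\log L$. By \eqref{eq:Rbound}, its right side is Lipschitz on bounded sets for $\|\cdot\|_L$, uniformly in $L$ and $M$. The contribution of $\mathcal P^M$ is $O(1/\log L)$. Let $\e>0$ and $T:=S/(c_*\log L)$. By Lemmas~\ref{lem:consistent} and \ref{lem:stab}, for all large $L$ and then all large $M$, the solution $w^M$ with data $z^M(0)$ exists on $[0,T]$ and satisfies
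\[
\sup_{t\le T}\|w^M(t)-z^M(c_*t\log L)\|_L\le\e .
\]
For fixed $L$, this bound and the equation give the hypothesis of Lemma~\ref{lem:average}.

Set $N:=ML$ and $\phi:=\sum_n(Mn)^{-s}z^M_n(0)$. By Lemma~\ref{lem:average}, the smooth solution $u$ with data $U(0)+\phi$ exists on $[0,T]$ for large $M$. The coefficients $v(T)-v^U(T)$ are within $O(\e)$ of $\tilde z^M(S)$ in $\ell^2L^2$. Hence $\omega^s\mm_N[u(T)-U(T)]$ is within $O(\e)$, in total variation, of $\sum_n|z_n(S)|^2\delta_{n^2/L^2}$. At time zero the corresponding measures are equal. Finally, as $L\to\infty$,
\[
\sum_n|z_n(\tau)|^2\psi(n^2/L^2)\to\frac1Q\sum_\la\int|g_\la(\tau,k)|^2\psi(k^2)\,dk
\]
for bounded continuous $\psi$, and $T\to0$. The factor $1/Q$ is removed by replacing $g$ with $Q^{1/2}g(Q\tau)$ beforehand. A diagonal argument completes the proof for $\kappa=1$.

The interaction coefficients of zonal harmonics are real. For $\kappa=-1$ the same proof therefore works with $\bar z_n$ in place of $z_n$.
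\end{proof}

\section{Proof of Theorem~\ref{thm:NI}}\label{sec:NI}

For $0<\e<1$, the measures $\delta_1$ and $\mu^\e:=(\delta_\e+\e\delta_{1/\e})/(1+\e)$ have the same mass and energy, and
\[
\int\omega^\sigma d\mu^\e=\frac{\e^\sigma+\e^{1-\sigma}}{1+\e}.
\]
As $\e\to0$, this tends to $0$ if $0<\sigma<1$ and to $\infty$ if $\sigma>1$. Take $\mu_0,\mu_1$ to be a common multiple of these two measures, in the appropriate order. For $\sigma>0$, $\sigma\neq1$, we can thus make
\begin{equation}\label{eq:ratio}
\int\omega^\sigma d\mu_1\Big/\int\omega^\sigma d\mu_0
\end{equation}
arbitrarily large, while prescribing $\int\omega^sd\mu_0>0$.

\begin{proof}[Proof of Theorem~\ref{thm:NI}]
Here $s>0$ and $s\ne1$. Choose a finite sum of harmonics $U(0)$ within $\delta/2$ of $\phi_0$ in $H^s$, and let $U$ be the corresponding smooth solution. Use \eqref{eq:ratio} with $\sigma=s$ to arrange that
\[
\int\omega^sd\mu_0<\frac{\delta^2}4,\qquad\int\omega^sd\mu_1>\big(\delta^{-1}+\|U(0)\|_{H^s}\big)^2 .
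\]
By Theorem~\ref{thm:transfer} and \eqref{eq:moment}, the solutions $u_j$ with large $j$ prove (1). Their data are finite sums of harmonics.

For (2), let $\mathcal G_j$ be the set of $\phi_0$ such that, for some $N\ge j$ and $T<1/j$, the solution $u_N$ exists on $[0,T]$ and $\|u_N(T)\|_{H^s}>j$. This set is open, since the projections map $H^s$ continuously into $C^\infty$ and smooth solutions depend continuously on their data. It is dense by the proof of (1). Baire's theorem applies to $\bigcap_j\mathcal G_j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:four}]
Apply Theorem~\ref{thm:transfer} with $U=0$, with $\int\omega^sd\mu_0<\delta^2$, and with \eqref{eq:ratio} larger than $\delta^{-2}$. The initial measures are supported in $\OO$, so their moments of order $\sigma$ converge to that of $\mu_0$. The lower limit of the moments of the final measures is at least that of $\mu_1$. The claim follows from \eqref{eq:moment}.
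\end{proof}

\appendix

\section{Products of spherical harmonics}\label{app:harm}

\begin{proof}[Proof of Lemma~\ref{lem:harm}]
(1) For $d\ge4$ this is the bilinear eigenfunction estimate of \cite{BGT05}. For $d=3$ the estimate there has a logarithmic loss, which was removed by Deng, Zhang and Zhao \cite{DZZ} using representation theory. We recall the argument. If $m'\le m\le2m'$, apply Sogge's bound $\|f\|_{L^4(\Sp^3)}\lesssim m^{1/4}\|f\|_{L^2}$ \cite{S}. Let $m>2m'$, and identify $\Sp^3$ with $SU(2)$, equipped with Haar probability measure. Then $f=\sqrt m\operatorname{tr}(A\pi_m)$, where $\pi_m$ is the irreducible representation of dimension $m$ and $\|A\|_{HS}=\|f\|_{L^2}$. Write $f'$ in the same way. The product $\pi_m\otimes\pi_{m'}$ is a multiplicity-free sum of representations $\pi_l$ with $l>m/2$. If $P_l$ are the associated projections, then
\[
\|ff'\|_{L^2}^2=\sum_l\frac{mm'}l\|P_l(A\otimes A')P_l\|_{HS}^2\le2m'\|A\|_{HS}^2\|A'\|_{HS}^2 .
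\]

(2) Let $\theta$ be the distance to the north pole. The function $e_m$ is a normalized Jacobi polynomial with parameters $(s,s)$ in $\cos\theta$. Let $\varsigma_k$ be the uniform probability measure on the sphere of radius $k$ in $\R^d$. By \cite[Theorems 7.32.2 and 8.1.1]{Sz},
\[
|e_m(\theta)|\lesssim\min(m,\theta^{-1})^{\frac{d-1}2}\quad(0<\theta\le\tfrac\pi2),\qquad
m^{-\frac{d-1}2}e_m(|x|/m)\to c\,\hat\varsigma_1(x),
\]
where $c>0$ and the convergence is locally uniform. For even degrees the two hemispheres contribute equally. Put $\theta=|x|/M$. Since $2(d-1)>d$, dominated convergence gives the limit
\[
\Gamma=c'(k_1k_2k_3k_4)^{\frac{d-1}2}\int_{\R^d}\prod_{i=1}^4\hat\varsigma_{k_i}(x)\,dx,\qquad c'>0,
\]
and also its continuity. Symmetry and homogeneity are clear, and the bound follows from (1).

(3) By Plancherel's theorem, the last integral is a positive multiple of the $L^2$ inner product of $\varsigma_{k_1}*\varsigma_{k_2}$ and $\varsigma_{k_3}*\varsigma_{k_4}$. The first convolution has a nonnegative density, which is positive for $|k_1-k_2|<|\xi|<k_1+k_2$, and similarly for the second. On the resonant set both annuli contain the sphere $|\xi|^2=k_1^2+k_2^2$, so $\Gamma>0$. The matrix in question is the Gram matrix of positive multiples of the functions $\varsigma_{k_i}*\varsigma_{k_i}$. Their supports are balls of distinct radii, so they are linearly independent.
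\end{proof}

\section{Counting resonances}\label{app:count}

The logarithm in the number of integer points on a split quaternary quadric is classical; see \cite{HB}. We need a count with one variable fixed, which can be done directly.

Let $a^2+b^2=c^2+n^2$ with $n\ge1$, $a\equiv n$ and $b\equiv c\pmod2$. The integer matrix
\[
Z=\frac12\begin{pmatrix}a+n&c-b\\ c+b&a-n\end{pmatrix}
\]
has rank one. Hence $Z=\gamma\,\xi\eta^{\mathsf T}$, with an integer $\gamma\ge1$ and primitive vectors $\xi,\eta\in\Z^2$ that are unique up to a common sign. Identifying $\Z^2$ with $\Z[i]$, we can write this as
\begin{equation}\label{eq:param}
n+ic=\gamma\xi\eta,\qquad a+ib=\gamma\xi\bar\eta=(n-ic)\,\xi/\bar\xi .
\end{equation}
Exchanging $\xi$ and $\eta$ changes the sign of $b$. For fixed $n$ and $\xi$, the possible values of $\zeta:=\gamma\eta$ form the line $\zeta_0+i\bar\xi\Z$. Thus $c$ runs over one residue class modulo $|\xi|^2$, and it determines $a$ and $b$.

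\begin{proof}[Proof of Lemma~\ref{lem:count}]
(1) After doubling all variables, we may assume the parity conditions. We count the solutions with $a>0$ and $|b|,|c|\le B$. We may assume $|\xi|\le|\eta|$, so that $|\xi|^2\le n+B$. There are $O(B)$ possible vectors $\xi$. This is clear if $n\le10B$. Otherwise it follows from primitivity and $|\xi_2/\xi_1|=|c+b|/(a+n)\le2B/n$. The count is therefore $\lesssim\sum_\xi(1+B|\xi|^{-2})\lesssim B\log B$.

(2) Write $(a,b,c)=(n_1,n_2,n_3)$, extend $F$ by zero, and fix $\e>0$. On the support of the sum, $|n+ic|\sim L$.

The number of solutions for which both $|\xi|^2$ and $|\eta|^2$ exceed $L^{1-\e}$ is
\[
\lesssim\sum_{L^{1-\e}<|\xi|^2\lesssim L}L|\xi|^{-2}\lesssim\e L\log L+L .
\]
If neither exceeds $L^{1-\e}$, then $\gamma$ is a divisor of $n$ with $\gamma\gtrsim L^\e$. By (1) and the divisor bound there are $o(L)$ such solutions. It remains to evaluate the sum over $|\xi|^2\le L^{1-\e}$ and the analogous sum for $\eta$.

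The congruence conditions depend only on the class of $(\xi,\zeta)$ modulo $Q$. Fix a class with $\xi$ primitive modulo $Q$ and $\operatorname{Re}(\xi\zeta)\equiv n$. For each primitive $\xi$ in it, $c$ runs over exactly one progression with difference $Q|\xi|^2=o(L)$. By \eqref{eq:param} the sum over this progression is
\[
\frac L{Q|\xi|^2}\Big(\int_\R F\big((k-iy)\xi/\bar\xi,\,y\big)\,dy+o(1)\Big),
\]
uniformly in $\xi$. By M\"obius inversion, the primitive vectors in a primitive class modulo $Q$ have a positive density independent of the class, and they are equidistributed in angle. Summation in $\xi$ therefore gives
\[
C_Q(1-\e)L\log L\Big(\int F\,d\nu_k+o(1)\Big),\qquad C_Q>0 .
\]

We now count the admissible classes, using the Chinese remainder theorem. Modulo $q_0$ the conditions are $a\equiv b\equiv c\equiv n\equiv1$. The number of classes is a constant, which is positive because $\xi=1+i$, $\zeta=1$ is admissible.

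Next let $p$ divide $q$. Consider the triples $(a,b,c)$ modulo $p^3$ whose squares are $r+\la_1$, $r+\la_2$, $r+\la_3$. Each satisfies $\det Z\equiv0\pmod{p^3}$. We claim that on average they have $p^2(p-1)$ factorizations $Z\equiv\xi\zeta^{\mathsf T}$ with $\xi$ primitive.

If $Z$ has a unit entry, the factorization exists and is unique up to a unit, and the claim is immediate. Otherwise $\la_1=\la_2=\la_3=\la$ and $p=p_\la$. Then $(a,b,c,n)=p(a',b',c',n')$, with each primed variable congruent to $\pm1$ modulo $p$, and $Z=pZ'$, where $Z'$ has a unit entry. Factorizations correspond to $\zeta=p\zeta'$ with $Z'\equiv\xi\zeta'^{\mathsf T}\pmod{p^2}$. They exist exactly when $a'^2+b'^2\equiv c'^2+n'^2\pmod{p^2}$, which holds for $2$ of the $2p$ values of $a'$. In that case there are $p(p-1)\cdot p^2$ of them, the last factor counting the lifts of $\xi$. The average is again $p^2(p-1)$.

The number of admissible classes is thus a positive constant times $\rho_{\la_1}\rho_{\la_2}\rho_{\la_3}$. The sum with $|\eta|^2\le L^{1-\e}$ is treated in the same way after replacing $b$ by $-b$. This changes neither the integral nor the conditions modulo $q$, and affects only the constant arising modulo $q_0$. Letting $\e\to0$ finishes the proof.
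\end{proof}

\end{document}
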